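\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\X}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}

\title{Hyperbolization of extensions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
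\maketitle

\begin{abstract}
Let $N$ be a non-elementary hyperbolic group that is normal in a finitely generated group $E$. We prove that $E$ is hyperbolic if and only if the conjugacy classes of infinite order elements of $N$ grow exponentially, at a common rate, under the action of $E/N$. No irreducibility is required, $N$ may have torsion and any number of one-ended factors, and $E/N$ is not assumed to be hyperbolic. Equivalently, $E$ is hyperbolic if and only if it has an action on a hyperbolic space, not necessarily proper or cobounded, in which the infinite order elements of $N$ are loxodromic and $E/N$ is undistorted. As an application we give a criterion for a subgroup of a hyperbolic group to be hyperbolic.
\end{abstract}
\tableofcontents

\section{Introduction}\label{s:intro}

An exact sequence of finitely generated groups
$$1\to N\to E\to Q\to 1$$
determines a homomorphism $Q\to\Out(N)$, and hence an action of $Q$ on the set of conjugacy classes of $N$. Suppose that $N$ is hyperbolic. One would like to tell from this action whether $E$ is hyperbolic.

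For $Q=\Z$ the answer is classical. If $N$ is a closed surface group (Thurston; see also \cite{bf:comb}) or a free group (Brinkmann \cite{br}), then $E$ is hyperbolic exactly when no non-trivial conjugacy class is periodic. Feighn and Handel reprove Brinkmann's theorem with completely split relative train track maps in the appendix of \cite{fh}, and combine it with their algorithm to decide hyperbolicity. One can view these theorems as having two parts. A normal form, such as a relative train track map \cite{bh}, shows that each conjugacy class grows exponentially. One must then show that the growth is uniform over all classes, which is the flaring condition of \cite{bf:comb}.

For general $Q$, flaring is still necessary and sufficient by work of Mj and Sardar \cite{ms}, but there is no normal form with which to verify it. If $N$ is a closed surface group then Teichm\"uller geometry is a substitute: $E$ is hyperbolic exactly when $Q$ has finite kernel and convex cocompact image in the mapping class group \cite{fm,ha,kel}, and by \cite{bbkl} convex cocompact means undistorted and purely pseudo-Anosov. For free groups, Dowdall and Taylor \cite{dt1} ask which subgroups of $\Out(F_n)$ give hyperbolic extensions. Extending \cite{bfh}, they prove that purely atoroidal subgroups that quasi-isometrically embed in the free factor complex do, and in \cite{dt2} they characterize the extensions that arise in this way. Their condition fails already for a reducible atoroidal automorphism. Groups generated by high powers of reducible automorphisms are treated in \cite{uy,gg}.

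Our main theorem applies to every non-elementary hyperbolic $N$ and every $Q$. Fix word metrics $|\cdot|$ on $N$ and $Q$. Write $\|c\|$ for the length of a shortest element in the $N$-conjugacy class of $c$, and $\bar g$ for the image of $g\in E$ in $Q$.

\begin{thm}\label{main}
Let $1\to N\to E\to Q\to 1$ be exact, with $E$ finitely generated and $N$ non-elementary hyperbolic. The following are equivalent.
\begin{enumerate}
\item $E$ is hyperbolic.
\item There are $\lambda>1$ and $C>0$ such that $\|c\|\cdot\|qc\|\ge\lambda^{|q|}/C$ for all $q\in Q$ and all infinite order $c\in N$.
\item There is $\lambda>1$ such that each infinite order $c\in N$ satisfies $\|qc\|\ge\lambda^{|q|}$ for all but finitely many $q\in Q$.
\item $E$ acts by isometries on a hyperbolic geodesic space $Z$ so that each infinite order element of $N$ is loxodromic and so that, for some $z\in Z$ and $C>0$, we have $d(z,gz)\ge|\bar g|/C-C$ for all $g\in E$.
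\end{enumerate}
\end{thm}

The main implication is (3)$\implies$(1). Condition (3) is checked one conjugacy class at a time, and the finite set of exceptions may depend on the class in any way. Hyperbolicity of $Q$, and even its finite presentability, is part of the conclusion. In (4) no lower bound on translation lengths is assumed.

\begin{corollary}\label{c:subgroups}
Let $G$ be a hyperbolic group and $\phi:G\to H$ a homomorphism to a finitely generated group. If $E<G$ is finitely generated, $\phi(E)$ is undistorted in $H$ and $E\cap\ker\phi$ is hyperbolic, then $E$ is hyperbolic.
\end{corollary}

\begin{proof}
Let $N=E\cap\ker\phi$. The $G$-length of $g\in E$ is bounded below by a linear function of the length of $\phi(g)$ in $\phi(E)$. If $N$ is finite then $E$ is therefore undistorted in $G$. If $N$ is two-ended then so is its normalizer, and hence so is $E$. Otherwise the Cayley graph of $G$ satisfies (4).
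\end{proof}

For $q\in Q$, let $L(q)$ be the minimum, over automorphisms representing $q$, of the maximal length of the image of a generator of $N$. After rescaling by $L(q)$, sequences of distinct elements of $\Out(N)$ subconverge to actions of $N$ on $\R$-trees \cite{be,pa}.

\begin{corollary}\label{c:trees}
Suppose that $L(q)\ge\lambda^{|q|}$ for some $\lambda>1$ and all but finitely many $q$, and that no infinite order element of $N$ is elliptic in a limit tree of $Q$. Then $E$ is hyperbolic.
\end{corollary}

\begin{proof}
For each infinite order $c$ we have $\liminf_{q\to\infty}\|qc\|/L(q)>0$, so (3) holds.
\end{proof}

\begin{remark}
The hypothesis that $N$ is hyperbolic cannot be dropped, since $\Z^2\rtimes\Z$ with Anosov monodromy satisfies (3). Our proof needs the rate $\lambda$ in (3) to be independent of $c$ (see Lemma~\ref{cauchy}), and we do not prove the statement in which it may depend on $c$. The case that $N$ is a closed surface group follows from the work cited above, and we use that work.
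\end{remark}

In Section~\ref{s:prelim} we reduce to the case that $N$ is a free product of a free group and closed surface groups. This case cannot be handled one factor at a time, because the free part need not be invariant and lengths relative to the surface factors need not grow. We work instead with a compact dynamical system whose points are pairs consisting of a bi-infinite geodesic in $Q$ and a geodesic current on $N$. (Currents are used to prove flaring in \cite{kal,uy}.) If flaring fails then some current has bounded length along some geodesic. Three ingredients rule this out.
\begin{itemize}
\item Section~\ref{s:branching} proves an index inequality in the style of Gaboriau--Levitt \cite{gl}. It takes the place of a train track: at a suitable scale, the image of a word is locally covered by a number of images of generators that depends only on $N$.
\item Sections~\ref{s:stretch} and \ref{s:attracting} deduce that a current that has grown exponentially for long enough continues to do so.
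\item Section~\ref{s:neutral} shows, by unfolding laminations, that no ergodic measure has Lyapunov exponent zero.
\end{itemize}
Theorem~\ref{main} is proved in Section~\ref{s:proof}. Its statement, and the use of invariant measures, were suggested by the characterizations of dominated cocycles and Anosov representations by exponential singular value gaps \cite{bg,bps,klp}.

\section{Preliminaries}\label{s:prelim}

\subsection{Reduction to free products}

The following argument is familiar from the study of normal subgroups of hyperbolic groups; compare \cite{rs}.

\begin{lemma}\label{reduction}
If $Q$ is infinite and Theorem~\ref{main}(3) holds, then $N$ has a characteristic subgroup of finite index that is a free product of a finite rank free group and finitely many closed orientable hyperbolic surface groups.
\end{lemma}

\begin{proof}
By \cite{du}, $N$ splits over finite groups with finite or one-ended vertex groups. The one-ended vertex groups are hyperbolic and their finitely many conjugacy classes are permuted by $Q$. Let $H$ be one of them. By (3), no infinite order element of $H$ has a conjugacy class with finite $\Out(H)$-orbit. In particular $\Out(H)$ is infinite, so $H$ splits over a two-ended subgroup \cite{pa,bf:stable}. If $H$ were not virtually a surface group, its canonical splitting \cite{bow} would have an edge, and a generator of a characteristic infinite cyclic subgroup of the edge group would have finite orbit. Thus every vertex group is finite or virtually a surface group. It follows that $N$ is residually finite, and so virtually torsion-free. A sufficiently deep characteristic subgroup of finite index has the required form.
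\end{proof}

This subgroup is normal in $E$ and condition (3) passes to it. If $Q$ is finite then $E$ is hyperbolic. In proving (3)$\implies$(1) we may therefore adopt the following.

\begin{conv}\label{conv}
Until the end of Section~\ref{s:flaring}, $Q$ is infinite, $N=F_n*S_1*\dots*S_p$ with $S_j$ a closed orientable surface group of genus $g_j\ge2$, and there is $\kappa>0$ such that:
\begin{description}
\item[(Growth)] Each $c\ne1$ satisfies $\|qc\|\ge e^{\kappa|q|}$ for all but finitely many $q\in Q$.
\end{description}
Sections~\ref{s:standard}, \ref{s:branching} and \ref{s:unfolding} do not involve $Q$. They apply equally to the non-trivial free factors of $N$, which have the same form by the Kurosh theorem.
\end{conv}

\subsection{Standard notation and definitions}\label{s:standard}

Generate $N$ by a basis of $F_n$ and finite generating sets of the $S_j$. Take a vertex, attach $n$ loops of length one, and join the vertex by an edge of length one to a hyperbolic surface for each $S_j$. The universal cover $X$ is a proper CAT($-1$) space on which $N$ acts freely and cocompactly. Let $o\in X$ be the base lift of the vertex. Collapsing the hyperbolic planes in $X$ gives a simplicial $N$-tree $Y$ with trivial edge stabilizers. For a free factor of $N$ we make the same construction with the same hyperbolic surfaces. From now until the end of Section~\ref{s:flaring}, $\|c\|$ denotes translation length in $X$. This changes $\|c\|$ by a bounded factor, so (Growth) persists after decreasing $\kappa$.

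Neighborhoods are closed. The distance to a geodesic is a convex function on $X$. We fix $\delta\ge1$ such that triangles are $\delta$-slim and the following hold for all geodesics $\sigma$ and $\tau$.
\begin{description}
\item[(Trim)] If $\sigma$ lies in the $r$-neighborhood of $\tau$, then removing length $r+\delta$ from each end of $\sigma$ leaves a subset of the $1$-neighborhood of $\tau$.
\item[(Project)] If $d(\sigma,\tau)\ge1$, then the nearest point projection of $\sigma$ to $\tau$ has diameter at most $\delta$.
\end{description}

A {\em line} is a bi-infinite geodesic in $X$, or equivalently a pair of distinct points of $\partial N$. A {\em lamination} is a non-empty closed set of lines that is invariant under $N$ and under reversal; its elements are {\em leaves}. A {\em current} is a Radon measure $\mu$ on the space of lines with the same invariance. It corresponds to a finite flow invariant measure $m_\mu$ on the compact space $\G$ of unit speed parametrized lines modulo $N$. The {\em length} $\|\mu\|$ is the total mass of $m_\mu$. The currents of length one form a compact set, every lamination supports one, and $\Out(N)$ acts continuously on currents. A non-trivial conjugacy class $c$ determines a current of length $\|c\|$, and positive multiples of these are dense \cite{bon}.

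A {\em free factor system} is a possibly empty set $\{[A_1],\dots,[A_k]\}$ of conjugacy classes of non-trivial subgroups such that $A_1*\dots*A_k$ is a free factor of $N$. It is {\em proper} if it is not $\{[N]\}$. It {\em carries} a line if both endpoints lie in one translate of some $\partial A_i$. Free factors are quasiconvex and malnormal, and rank is additive under free products. As in a free group, two systems have a meet, which carries every line that both carry, and descending chains of systems are finite. Thus there is a smallest system carrying a given set of lines, called its {\em free factor support}. The set {\em fills} if this is $\{[N]\}$. Currents carried by a free factor $A$ are identified with currents on $A$, and the two resulting lengths agree up to a factor depending only on $A$.

If $\Phi$ is an automorphism of $N$ then $\Phi(S_j)$ stabilizes a plane in $X$. Thus $h\mapsto\|\Phi(h)\|$ is the length function of a marked hyperbolic structure for $S_j$.

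\begin{definition}
A set of automorphisms of $N$ is {\em tame} if, for each $j$, these structures accumulate in Thurston's boundary only at minimal filling measured laminations.
\end{definition}

\subsection{The surface factors}

\begin{lemma}\label{surfaces}
\begin{enumerate}
\item The set of automorphisms representing elements of $Q$ is tame.
\item Suppose that $\eta\ne0$ is a current carried by $S_j$, and that $(q_t)_{t\in\Z}$ satisfies $|q_tq_s^{-1}|=|t-s|$. Then $\|q_t\eta\|$ grows exponentially as $t\to+\infty$ or as $t\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite index subgroup $Q_j<Q$ preserves $[S_j]$ and maps to the mapping class group of $S_j$. The logarithm of the length of the image of a fixed curve is bounded above linearly in the word length of a mapping class. So (Growth) implies that the kernel is finite and that the image is undistorted and purely pseudo-Anosov. By \cite{bbkl} the image is convex cocompact. For such a group, the limit set in Thurston's boundary consists of minimal filling laminations, and the orbit of a bi-infinite quasigeodesic follows a cobounded Teichm\"uller geodesic at linear speed \cite{fm,kel}. The structures defined by $Q$ lie in finitely many $Q_j$-orbits, so (1) follows. Along a cobounded Teichm\"uller geodesic with foliations $\nu^\pm$, the length of $\eta$ at time $\tau$ is comparable to $e^\tau i(\eta,\nu^+)+e^{-\tau}i(\eta,\nu^-)$. This gives (2).
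\end{proof}

\section{Bounded branching}\label{s:branching}

\begin{definition}
For an automorphism $\Phi$ of $N$ and $y\in X$, a {\em $(\Phi,y)$-edge} is a geodesic $[gy,g\Phi(a)y]$ with $g\in N$ and $a$ a generator.
\end{definition}

If $|g|\le R$ then $[y,\Phi(g)y]$ is close to a union of $R$ edges. The next proposition gives a local bound that is independent of $R$.

\begin{prop}\label{branching}
There is $D_0$, depending only on $X$, with the following property. For each tame set of automorphisms and each $R\ge1$ there is $R'\ge4$ such that if $\Phi$ belongs to the set, $L\ge R'$ and
\begin{equation}\label{e:long}
\|\Phi(h)\|\ge R'L\quad\text{whenever }0<|h|\le R',
\end{equation}
then for all $y\in X$ and $|g|\le R$, each subsegment of $[y,\Phi(g)y]$ of length at most $L$ lies in the $D_0$-neighborhood of a union of at most $D_0$ $(\Phi,y)$-edges.
\end{prop}

\subsection{An index inequality}

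We prove Proposition~\ref{branching} with $D_0=(2d+2)\delta$, where
$$d=2n+2p+2+\sum_j(4g_j-4).$$
Suppose that for some $R$ and each $R'=k$ there is a counterexample $\Phi_k$, $L_k$, $y_k$, with subsegment $I_k$. After passing to a subsequence, $g$ is independent of $k$, and $g\ne1$.

Choose a non-principal ultrafilter. The ultrapower of $X$ has a metric with values in the ultrapower $\R^*$ of $\R$. Let $O<\R^*$ be the convex subgroup of elements bounded in absolute value by an integer multiple of $(L_k)$, and identify points whose distance lies in $O$. The quotient $\T$ is geodesic and $0$-hyperbolic, so it is a tree over the divisible ordered group $\R^*/O$; see \cite{ch} for such trees. The group $N$ acts on $\T$ through $(\Phi_k)$, and the action is free by \eqref{e:long}. Each non-trivial element has an axis, which is a closed subtree. Let $y\in\T$ be the point defined by $(y_k)$.

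If a subgroup $H$ preserves a subtree $K$ and all but finitely many $H$-orbits in $K$ have valence two, the {\em index} of $K/H$ is $\sum_{v\in K/H}(\val_K(v)-2)$. A {\em finite subtree} is the hull of a non-empty finite set. Its index, with $H$ trivial, is $-2$.

\begin{lemma}\label{surface index}
For each finite set $P\subset\T$ there is an $S_j$-invariant subtree $K_j\supset P$ such that $K_j/S_j$ has index at most $4g_j-4$ and every point of valence less than two lies in $S_jP$.
\end{lemma}

\begin{proof}
Let $K$ be the union of the axes of the non-trivial elements of $S_j$. The bridge between two disjoint axes lies in the axis of the product. Thus $K$ is a subtree, each of its segments is covered by three axes, and each direction in $K$ is a direction along an axis.

\medskip\noindent{\bf Step 1:} {\em $K/S_j$ has index $4g_j-4$.} Let $w_k$ minimize the maximal displacement $\lambda_k$ of the generators of $S_j$, acting through $\Phi_k$ on their invariant plane. Then $\lambda_k/L_k\to\infty$. Call a point of $\T$ {\em near} if its distance from $(w_k)$ is at most an integer multiple of $(\lambda_k)$. Rescaling by $\lambda_k$ collapses the subtree of near points onto an $\R$-tree with a non-trivial $S_j$-action \cite{be,pa}. By tameness, the minimal subtree $\bar K$ of this $\R$-tree is dual to a minimal filling measured lamination. The action on $\bar K$ is free, and its branch points correspond to the complementary ideal polygons. Hence $\bar K/S_j$ has index $4g_j-4$. The near part of each axis in $K$ maps onto the corresponding axis in $\bar K$.

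If two axes share a point that is not near, then their images in $\bar K$ share a ray. The two elements then commute, so they are powers of a common element and have the same axis. Thus points of $K$ that are not near have valence two.

Given $\bar v\in\bar K$, choose one point of $K$ over each direction at $\bar v$. Two points over the same direction are joined by a segment that misses the fiber of $K$ over $\bar v$, and each axis that meets the fiber leaves it in two distinct directions. So the fiber lies in the hull of the chosen points and has the same valences there as in $K$. It also contains all branch points of this hull. The sum of $\val_K-2$ over the fiber is therefore $\val_{\bar K}(\bar v)-2$. This completes Step~1.

\medskip\noindent{\bf Step 2:} {\em Adding the points of $P$.} Suppose that $K'\supset K$ is an invariant subtree and that $w\notin K'$. The set $\alpha=[w,v]\setminus K'$ is independent of $v\in K'$. For $h\in S_j\setminus\{1\}$, it lies in the segment from $w$ to the axis of $h$, so distance to that axis is injective on $\alpha$. This distance is $h$-invariant and $h$ has no fixed point, so $h\alpha\cap\alpha=\emptyset$. In the subtree $K'\cup S_j\alpha$, the point $w$ therefore has valence one and the other points of $\alpha$ have valence two. At most one orbit in $K'$ gains a direction, and it gains only one because the action is free. Thus the index does not increase. Add the points of $P$ in this way, one at a time.
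\end{proof}

The count in the next proof is adapted from \cite{gl}.

\begin{lemma}\label{valence}
Let $B$ be the ball of radius $R$ about $1\in N$ and let $K$ be the hull of $By$. Each point of $K$ has valence at most $d$ in $K$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{surface index} with $P=By$ to obtain $K_j\supset K$. For each basis element $a$ of $F_n$, the set $K_a=K\cap a^{-1}K$ is a finite subtree containing $y$. Define a weighted graph as follows.
\begin{itemize}
\item Each $v\in K$ is a vertex of weight $\val_K(v)-2$. Each orbit $S_jv\subset K_j$ is a vertex of weight $\val_{K_j}(v)-2$.
\item Each $v\in K_a$ gives an edge from $v$ to $av$ of weight $\val_{K_a}(v)-2$.
\item Each $v\in K$ gives, for each $j$, an edge from $v$ to $S_jv$ of weight $\val_K(v)-2$.
\end{itemize}
The graph is a forest, since an embedded circuit would give a non-trivial reduced word in the free product that fixes a point of $\T$. Only finitely many weights are non-zero. Define the {\em excess} of a component to be the sum of its vertex weights minus the sum of its edge weights. The total excess is at most
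$$-2+\sum_j(4g_j-4)+2n+2p=d-4.$$

The weight of an edge is at most the weight of each of its endpoints. Root a component at any vertex and match each edge with its endpoint farther from the root. This shows that the excess of a component is at least the weight of each of its vertices. Negative vertex weights occur only at points of $By$ and their $S_j$-orbits. These lie in a single component because $B$ is connected. That component has excess at least $-2$ and all others have non-negative excess. So each component has excess at most $d-2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{branching}]
The segments $I_k$ determine a point $v\in[y,gy]\subset K$. A geodesic word for $g$ gives a sequence of distinct points of $By$ from $y$ to $gy$, and the corresponding consecutive points in $X$ bound $(\Phi_k,y_k)$-edges. Sort these points into classes according to their direction at $v$, with $v$ in a class by itself if it occurs. There are at most $d+1$ classes, and $y$ and $gy$ lie in different ones.

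Starting at $y$, jump to the last point of the sequence in the current class, cross the next edge if there is one, and repeat. In $X$ this gives a broken geodesic from $y_k$ to $\Phi_k(g)y_k$ made of at least one and at most $d$ edges, and at most $d+1$ jumps. A non-trivial jump misses $v$ in $\T$, so its distance from $I_k$ tends to infinity along the ultrafilter. By slimness of polygons, for almost every $k$ the segment $I_k$ lies in the $D_0$-neighborhood of the edges that were used. This is a contradiction.
\end{proof}

\subsection{Counting pieces}

\begin{definition}
A geodesic segment is a {\em $(\Phi,y)$-piece} if it has length at most one or lies in the $1$-neighborhood of a $(\Phi,y)$-edge. For $c\ne1$, let $J_{\Phi,y}(c)$ be the infimum of $k/m$ over all covers of a fundamental domain of the axis of $c^m$ by $k$ pieces. For a current $\mu$, let $J_{\Phi,y}(\mu)$ be the lower limit of $rJ_{\Phi,y}(c)$ as $rc\to\mu$. This is a lower semicontinuous homogeneous function of $\mu$. We omit $y$ when $y=o$.
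\end{definition}

By convexity and (Trim), a segment in the $r$-neighborhood of a union of at most $r$ edges is covered by a number of pieces that depends only on $r$.

\begin{lemma}\label{pieces}
There is $D\ge1$, depending only on $X$, such that the following hold for all $y$ and $\mu$.
\begin{enumerate}
\item $J_{\Phi,y}(\mu)\le D\|\Phi^{-1}\mu\|$ for every $\Phi$.
\item For each automorphism $\Theta$ there is $C$ such that $J_{\Theta\Phi}(\Theta\mu)\le CJ_\Phi(\mu)$ for every $\Phi$.
\end{enumerate}
If $\Phi$, $R$ and $L$ are as in Proposition~\ref{branching}, with $R$ an integer, then also:
\begin{enumerate}\setcounter{enumi}{2}
\item $J_{\Phi,y}(\mu)\le D\big(\|\Phi^{-1}\mu\|/R+\|\mu\|/L\big)$.
\item $J_\Phi(\mu)\le D\big(J_{\Phi\Theta}(\mu)+\|\mu\|/L\big)$ if $|\Theta(a)|\le R$ for each generator $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider a conjugacy class $c$. For (2), apply a $\Theta$-equivariant quasi-isometry fixing $o$. It takes the axis of $c$ close to the axis of $\Theta(c)$, and $\Phi$-edges close to $\Theta\Phi$-edges.

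For (1) and (3), represent $\Phi^{-1}(c)$ by a word $w$ of length comparable to $\|\Phi^{-1}c\|$. Cut $w^R$ into $|w|$ subwords of length $R$, taking $R=1$ for (1). This gives a broken geodesic from $y$ to $\Phi(w^R)y$ with $|w|$ sides, whose projection to the axis of $\Phi(w)$ covers a fundamental domain of $\Phi(w^R)$. On each side, the points within distance one of the axis form a subsegment, and (Project) applies to what remains. Hence the fundamental domain is a concatenation of at most $(2\delta+3)|w|$ segments, each of length at most one or in the $1$-neighborhood of a side. This proves (1).

By Proposition~\ref{branching}, a segment $\sigma$ in the $1$-neighborhood of a translate of $[y,\Phi(g)y]$ with $|g|\le R$ is covered by at most $C(1+|\sigma|/L)$ pieces, where $C$ depends only on $D_0$. Applying this to the segments just constructed gives (3). Applying it to the $\Phi\Theta$-pieces of a cover, shrunk so as to have disjoint interiors, gives (4).
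\end{proof}

\section{Stretching along leaves}\label{s:stretch}

\subsection{The dynamical system}

\begin{notn}
Let $\Sigma$ be the image in $Q$ of a finite symmetric generating set of $E$. A finite or infinite sequence $(s_t)$ in $\Sigma$ is {\em geodesic} if $|s_ts_{t-1}\cdots s_{r+1}|=t-r$ whenever $r<t$ and the product is defined. Set $q_0=1$ and $q_t=s_tq_{t-1}$. For a current $\mu$ write $\mu_t=q_t\mu$.

Let $\X$ be the compact space of pairs $x=(\omega,\mu)$, where $\omega=(s_t)_{t\in\Z}$ is geodesic and $\|\mu\|=1$. Define a homeomorphism $\theta$ of $\X$ by shifting $\omega$ and replacing $\mu$ by $\mu_1/\|\mu_1\|$. The Birkhoff sums of the continuous function $\log\|\mu_1\|$ are $\log\|\mu_t\|$. Its integral with respect to an invariant probability measure is the {\em exponent} of the measure. {\em Time reversal} replaces $s_t$ by $s_{1-t}^{-1}$. It conjugates $\theta$ to $\theta^{-1}$ and changes the sign of exponents.
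\end{notn}

For $s\in\Sigma$ choose a representative $\Phi_s$ and a continuous $\Phi_s$-equivariant map $f_s:X\to X$ fixing $o$. It is a quasi-isometry. For an oriented line $\ell$, define $\pi_s:\ell\to\Phi_s(\ell)$ by letting $\pi_s(y)$ be the last of the projections to $\Phi_s(\ell)$ of the points $f_s(y')$ with $y'\le y$. This map is continuous and monotone, and by the Morse lemma it is at uniformly bounded distance from $f_s$. Given $\omega$ and $r\le t$, let $f_{r,t}$ and $\pi_{r,t}$ be the compositions corresponding to $s_{r+1},\dots,s_t$.

\begin{lemma}\label{formula}
For every current $\mu$ and every $K>0$,
$$K\|\mu_t\|=\int_\G d\big(\pi_{r,t}\ell(0),\pi_{r,t}\ell(K)\big)\,dm_{\mu_r}(\ell).$$
\end{lemma}

\begin{proof}
By monotonicity and flow invariance the integral is linear in $K$. Replacing $\pi_{r,t}$ by $f_{r,t}$ makes it continuous in $\mu$ and changes it by at most $C\|\mu\|$, with $C$ independent of $K$. Dividing by $K$ and letting $K\to\infty$ shows that the original integral is continuous in $\mu$. The formula holds for conjugacy classes by equivariance, and so in general by density.
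\end{proof}

\subsection{Maximal stretch}

\begin{definition}
For $x\in\X$ and $r\le T$, the {\em mass} of a segment in an oriented leaf of $\supp\mu_r$ is the length of its image under $\pi_{r,T}$. Let $b(r,T)$ be the larger of $1$ and the supremum of the masses of unit segments. Set $B_T(x)=\max_{0\le r\le T}b(r,T)$.
\end{definition}

\begin{lemma}\label{sections}
There is $C$ with the following property. Let $\ell$ be a leaf of $\supp\mu$, and let $z,z'\in X\cup\partial X$ be points other than its endpoints. Let $d_t$ be the distance between the projections of $f_{0,t}(z)$ and $f_{0,t}(z')$ to the image $\ell_t$ of $\ell$ at time $t$. Then $d_T\le(d_0+CT)B_T(x)$ for $T\ge1$.
\end{lemma}

\begin{proof}
Quasi-isometries commute with projections to lines up to bounded error. So if $y_t$ is the projection of $f_{0,t}(z)$, then $d(\pi_{t-1,t}y_{t-1},y_t)$ is uniformly bounded. Summing masses gives $d(\pi_{0,T}y_0,y_T)\le C'TB_T$. The same holds for $z'$, and the segment between the two projections at time $0$ has mass at most $(d_0+1)B_T$.
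\end{proof}

The length of a current records only the average stretch. The next lemma controls the maximal stretch. The selection of times in its proof is due to Pliss \cite{pl}.

\begin{lemma}\label{maximal}
If an ergodic measure has exponent at most zero, then $\frac1T\log B_T\to0$ almost everywhere.
\end{lemma}

\begin{proof}
Choose an integer $C_1\ge2$ such that each $\pi_s$ takes unit segments to segments of length at most $C_1$. Then $b(r,T)\le C_1b(r+1,T)$ and $b(T,T)=1$. By (Trim) there is an integer $C_2$ with the following property. If $I$ and $I^*$ are segments of oriented lines and $I$ lies in the $1$-neighborhood of $I^*$, then removing length $C_2$ from each end of $\pi_s(I)$ leaves a subset of the $1$-neighborhood of $\pi_s(I^*)$.

Fix $\ep>0$. Choose $m$ so that $2C_2\sum_{j>m}e^{-\ep j}<1/4$, and let $K=C_1^m$. For a segment $I$ of length at most $K$ in a leaf of $\supp\mu$, consider the $m_\mu$-measure of the set of lines having a lift $\ell$ such that $I$ lies in the $1$-neighborhood of $\ell[0,K]$. Let $\rho(x)$ be the infimum of these measures. It is positive because $\supp m_\mu$ is compact.

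Suppose that $T$ is large and $B_T(x)\ge e^{3\ep T}$. Put $u(r)=\log b(r,T)-\ep(T-r)$. Then $u(T)=0$, $u(r)\le u(r+1)+\log C_1$, and $u$ reaches $2\ep T$ on $[0,T]$. Following the running maximum of $u$ as $r$ decreases, we find at least $\ep T/\log C_1$ times $r$ such that $u(r)\ge\ep T$ and $u(r)\ge u(t)$ for all $t\in[r,T]$. For such an $r$,
$$b(r,T)\ge e^{\ep T}\qquad\text{and}\qquad b(t,T)\le e^{-\ep(t-r)}b(r,T)\quad(r\le t\le T).$$
The first inequality forces $r+m\le T$.

Choose a unit segment at time $r$ with mass at least $b(r,T)/2$, and let $I_{r+m}$ be its image at time $r+m$. This has length at most $K$. Inductively, let $I_{t+1}$ be obtained from $\pi_{t,t+1}(I_t)$ by removing length $C_2$ from each end. The total mass removed is at most $2C_2\sum_{t>r+m}b(t,T)<b(r,T)/4$. So these segments are non-empty and $|I_T|\ge e^{\ep T}/4$. If $I_{r+m}$ lies in the $1$-neighborhood of $\ell[0,K]$, then by induction $I_T$ lies in the $1$-neighborhood of $\pi_{r+m,T}(\ell[0,K])$. Lemma~\ref{formula} gives
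\begin{equation}\label{e:robust}
K\|\mu_T\|\ge\|\mu_{r+m}\|\;\rho(\theta^{r+m}x)\,\big(e^{\ep T}/4-2\big).
\end{equation}

Choose $\rho_0>0$ so that $\{\rho<\rho_0\}$ has measure less than $\ep/(2\log C_1)$. By the ergodic theorem, for almost every $x$ and all large $T$, one of our times $r$ satisfies $\rho(\theta^{r+m}x)\ge\rho_0$, while $\|\mu_T\|\le e^{\ep T/2}\|\mu_t\|$ for all $0\le t\le T$. This contradicts \eqref{e:robust}. Hence, almost everywhere, $B_T<e^{3\ep T}$ for all large $T$.
\end{proof}

\section{The attracting set}\label{s:attracting}

For $x=(\omega,\mu)$ and $t\ge1$ let
$$\Psi_t=\Phi_{s_0}\Phi_{s_{-1}}\cdots\Phi_{s_{-t+1}}\qquad\text{and}\qquad J_t(x)=J_{\Psi_t}(\mu).$$
The automorphism $\Psi_t$ represents $q_{-t}^{-1}$, and its edges play the role of the iterated images of edges under a train track map. The function $J_t$ is lower semicontinuous on $\X$, and Lemma~\ref{pieces}(1) gives
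\begin{equation}\label{e:easy}
J_t(x)\le D\|\mu_{-t}\|.
\end{equation}

\begin{lemma}\label{cauchy}
For each $0<\ep\le\kappa/4$ there is $t_\ep$ such that, on $\X$,
$$J_t\le De^{\ep T}J_T+2De^{-\kappa t/2}\qquad\text{for all }T\ge t\ge t_\ep.$$
\end{lemma}

\begin{proof}
Choose $m$ with $2D\le e^{\ep m}$. Choose an integer $R$ so that each product of at most $m$ of the $\Phi_s$ takes generators to elements of length at most $R$. Let $R'$ be given by Proposition~\ref{branching} and Lemma~\ref{surfaces}(1). By (Growth), applied to finitely many elements, there is $t_\ep$ such that for $t\ge t_\ep$ the hypotheses of that proposition hold for $\Psi_t$ and $L=e^{\kappa t/2}$, whatever $\omega$ is. By Lemma~\ref{pieces}(4),
$$J_t\le DJ_{t+j}+De^{-\kappa t/2}\qquad(0\le j\le m).$$
Iterate this $k=\lceil(T-t)/m\rceil$ times, noting that $D^k\le De^{\ep T}$ and $De^{-\kappa m/2}\le1/2$.
\end{proof}

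\begin{definition}
The {\em attracting set} is the compact set
$$\cZ=\{x\in\X: J_t(x)\le2De^{-\kappa t/2}\text{ for all }t\ge t_{\kappa/4}\}.$$
\end{definition}

\begin{lemma}\label{membership}
Suppose that $x_k\to x$, that $T_k\to\infty$ and that $J_{T_k}(x_k)\le e^{-2\ep T_k}$ for some $\ep>0$. Then $x\in\cZ$. Moreover, $\cZ$ is $\theta$-invariant and supports every ergodic measure with positive exponent.
\end{lemma}

\begin{proof}
We may assume that $\ep\le\kappa/4$. Lemma~\ref{cauchy} and semicontinuity give $J_t(x)\le2De^{-\kappa t/2}$ for $t\ge t_\ep$. Apply Lemma~\ref{cauchy} again at $x$, with $\kappa/4$ in place of $\ep$, and let $T\to\infty$. This shows that $x\in\cZ$.

In particular, $\cZ$ is exactly the set of points at which $J_t$ decays exponentially. By Lemma~\ref{pieces}(2), applied to $\Phi_{s_1}^{\pm1}$, the numbers $J_{t+1}(\theta x)$ and $J_t(x)$ agree up to a bounded factor. So $\cZ$ is invariant. The last assertion follows from \eqref{e:easy} and the ergodic theorem.
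\end{proof}

\begin{prop}\label{trap}
There is an open set $U\supset\cZ$ such that $\|\mu_t\|$ grows exponentially as $t\to+\infty$ for each $(\omega,\mu)\in U$.
\end{prop}

\begin{proof}
{\bf Step 1:} {\em Each ergodic measure on $\cZ$ has positive exponent.} Let $x\in\cZ$, let $T$ be large and set $L=e^{\kappa T/2}/(8D)$. The current $\mu$ is a limit of normalized closed geodesics that are covered by at most $3De^{-\kappa T/2}$ pieces per unit length. On each of them, at least half of the segments of length $L$ lie in a single piece. The condition that $\ell[0,L]$ lie in the $1$-neighborhood of a $\Psi_T$-edge is closed in $\G$, so it holds for some leaf $\ell$ of $\supp\mu$.

The endpoints of this edge have projections to $\ell$ that are at least $L-C$ apart, with $C$ uniform. They are the images under $f_{-T,0}$ of two points at bounded distance. Lemma~\ref{sections} gives $B_T(\theta^{-T}x)\ge e^{\kappa T/3}$ for all large $T$, uniformly in $x$. Since $\cZ$ is invariant, $B_T\ge e^{\kappa T/3}$ on $\cZ$. Now apply Lemma~\ref{maximal}.

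\medskip\noindent{\bf Step 2:} {\em The set $U$.} There are $m\ge1$ and $\ep>0$ such that $\|\mu_m\|>e^{\ep m}$ on $\cZ$. Otherwise a limit of averages along orbit segments would be an invariant measure on $\cZ$ with exponent at most zero, contrary to Step~1. Let
$$U=\{x\in\X:\|\mu_{-T}\|<e^{-\ep T}\text{ for some }T\ge T_0\}.$$
This set is open, and it contains $\cZ$ by invariance. If $T_0$ is large enough then $\|\mu_m\|>e^{\ep m}$ throughout $U$. Indeed, counterexamples with $T_0\to\infty$ would accumulate at a point of $\cZ$ by \eqref{e:easy} and Lemma~\ref{membership}. It follows that if $x\in U$ with witness $T$, then $\theta^mx\in U$ with witness $T+m$. By induction $\|\mu_{jm}\|>e^{\ep jm}$ for all $j\ge1$.
\end{proof}

\section{Neutral measures}\label{s:neutral}

An ergodic measure on $\X$ is {\em neutral} if its exponent is zero. This section proves the following.

\begin{prop}\label{no neutral}
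There are no neutral measures.
\end{prop}

\subsection{Unfolding a lamination}\label{s:unfolding}

\begin{definition}
A lamination {\em has holonomy} if there are $w\in N\setminus\{1\}$ and unoriented leaves $\ell_0,\dots,\ell_k$ such that consecutive leaves share an endpoint and $\ell_k=w\ell_0$.
\end{definition}

Unfolding is used to study minimal laminations in \cite{chr}. The blow-up in Step~4 below is modeled on the use of local Whitehead graphs in \cite{bh,bfh}.

\begin{lemma}\label{unfold}
Let $\mu\ne0$ be a current whose support $\Lambda$ fills and has no leaf carried by any $S_j$. Let $(\Phi_k)$ be a tame sequence of automorphisms such that $\|\Phi_k(g)\|\to\infty$ for each $g\ne1$ and such that $\|\Phi_k^{-1}\mu\|$ is bounded.
\begin{enumerate}
\item Some proper free factor system carries all but finitely many minimal sublaminations of $\Lambda$.
\item If $\Lambda$ is minimal and does not have holonomy, then for some $a\ne1$ a subsequence of $\Phi_k(a)/\|\Phi_k(a)\|$ converges to a current supported in $\Lambda$.
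\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses imply that $N$ is neither cyclic nor a surface group. Since $\Lambda$ is closed, its leaves meet the planes of $X$ in segments of bounded length. They therefore project to lines in $Y$, and these lines cross only finitely many orbits of two-edge paths. We call these orbits {\em $\Lambda$-turns}.

\medskip\noindent{\bf Step 1:} {\em Leaves follow images of edges.} Let $h_k:Y\to Y$ be a $\Phi_k$-equivariant map taking vertices to vertices and edges to geodesics. The images of the vertices with non-trivial stabilizer are forced. Choose $h_k(o)$ so as to minimize the total length of the images of representatives of the edge orbits, and choose $y_k\in X$ over $h_k(o)$. The projection of a $(\Phi_k,y_k)$-edge to $Y$ lies in the union of two $h_k$-images of edges. For fixed $R$ and $L\ge R'$, condition \eqref{e:long} holds for large $k$. So $J_{\Phi_k,y_k}(\mu)\to0$ by Lemma~\ref{pieces}(3).

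We claim that each finite leaf segment $u\subset Y$ lies in the $h_k$-image of an edge for all large $k$. The lines crossing $u$ form a compact open set of positive $\mu$-measure. Thus closed geodesics approximating $\mu$ cross translates of $u$ a definite number of times per unit length. They can be chosen so that the number of pieces per unit length tends to zero with $k$, and so some piece meets an arbitrarily large number of these translates. Each edge of $Y$ lies in boundedly many translates of $u$, and all but boundedly many of the edges crossed by a piece are crossed by the nearby $(\Phi_k,y_k)$-edge. The claim follows. In particular, the total length of the images of edges tends to infinity.

\medskip\noindent{\bf Step 2:} {\em Trees carrying $\Lambda$.} Collapse any edges on which $h_k$ is constant, subdivide, and factor $h_k$ as a sequence of folds \cite{st,bf:bounding}. Twist the actions so that all maps are equivariant. Every tree in the sequence has trivial edge stabilizers, and its non-trivial vertex stabilizers are the conjugates of the $S_j$. Each fold reduces the number of edge orbits by one. By the choice of $h_k(o)$, each vertex of the first tree has two directions with distinct images in $Y$. The same is then true in all the trees, so none has a vertex of valence one.

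Consider a tree in the sequence with $m$ edge orbits. Form a finite directed graph whose vertices are its orbits of oriented edges. Draw an arrow from $e$ to $e'$, labeled by a $\Lambda$-turn, if some path consisting of translates of $e$ and $e'$ maps onto that turn. As edge stabilizers are trivial, a segment of a leaf lifts to the tree exactly when its sequence of turns labels a path in this graph. For given $m$ there are finitely many such graphs. By Step~1, if $m$ is fixed and large and $k$ is large enough, then every finite leaf segment lifts, and hence every leaf lifts. The lift of a leaf is unique because the map to $Y$ is a quasi-isometry.

For each large $m$ choose such a $k=k(m)$, with $k(m)\to\infty$, and call the tree $Y_m$. Every edge of $Y_m$ is crossed by a leaf. Otherwise collapsing the other orbits would give a non-trivial free splitting whose vertex groups carry $\Lambda$.

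The tree $Y_m$ has at most $3\rk(N)$ orbits of natural edges. After passing to a subsequence, these divide into {\em short} edges, of length bounded independently of $m$, and {\em long} edges, whose lengths tend to infinity. There is at least one long orbit. Let $\Delta_m$ be the union of the short edges and the natural vertices. The part of the directed graph spanned by edges of $\Delta_m$ has bounded size, so we may assume that it is independent of $m$. The set $\Lambda'$ of leaves that lift into $\Delta_m$ is then closed and independent of $m$. It is carried by the proper free factor system formed by the non-trivial stabilizers of components of $\Delta_m$.

\medskip\noindent{\bf Step 3:} {\em Proof of (1).} A minimal sublamination that is not contained in $\Lambda'$ crosses a long edge of every $Y_m$. Distinct minimal sublaminations are disjoint, so they do not share arbitrarily long segments. By the pigeonhole principle, at most $3\rk(N)$ of them are not contained in $\Lambda'$.

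\medskip\noindent{\bf Step 4:} {\em Under the hypotheses of (2), the components of $\Delta_m$ have trivial stabilizers for large $m$.} Now $\Lambda'=\emptyset$. Hence leaf segments in $\Delta_m$ have length bounded independently of $m$. Suppose that, for infinitely many $m$, a component $\Delta$ has stabilizer $H\ne1$. Let $W$ be the graph whose vertices are the long edges leaving $\Delta$, two being adjacent if some leaf crosses both. The group $H$ acts freely on the vertices, with at most $6\rk(N)$ orbits.

Some component of $W$ has non-trivial stabilizer. If not, equivariantly collapse $\Delta$ to a point and replace this point by a star with one new edge for each component of $W$. Attach the long edges of each component at the outer end of its new edge. The resulting tree has trivial edge stabilizers and no vertices of valence one, and no leaf crosses a new edge. This contradicts the assumption that $\Lambda$ fills.

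There is therefore a path $e_0,\dots,e_l$ in $W$ with $1\le l\le6\rk(N)$ and $e_l=we_0$ for some $w\ne1$. Map this configuration to $Y$ and translate it so that the first edge of the image of $e_0$ belongs to a fixed finite set. The first edges of the images of $e_{i-1}$ and $e_i$ are joined by boundedly many $\Lambda$-turns. So there are finitely many possibilities for $l$, for these first edges, and for $w$. Pass to a subsequence on which they are constant and on which the image of each $e_i$ converges to a ray, with endpoint $\xi_i$. Then $\xi_l=w\xi_0$, and $(\xi_{i-1},\xi_i)$ is a leaf because $\Lambda$ is closed. These leaves, followed by $w(\xi_0,\xi_1)$, show that $\Lambda$ has holonomy. This is a contradiction.

\medskip\noindent{\bf Step 5:} {\em Proof of (2).} By Step~4, $N$ is free, $X=Y$, and the components of $\Delta_m$ have uniformly bounded diameter. Let $a$ be a basis element and $k=k(m)$. The segment $h_k([o,ao])$ lifts to $Y_m$ and contains a fundamental domain of the axis of $\Phi_k(a)$. Apart from its two ends, this domain consists of long edges separated by paths of bounded length, and each long edge maps to a leaf segment. Its length tends to infinity. Hence for each $K$, the proportion of the subwords of length $K$ of the cyclic word $\Phi_k(a)$ that do not occur in $\Lambda$ tends to zero. Every limit of $\Phi_k(a)/\|\Phi_k(a)\|$ is therefore supported in $\Lambda$.
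\end{proof}

\subsection{Proof of Proposition~\ref{no neutral}}

Write $\Lambda_x=\supp\mu$ for $x=(\omega,\mu)$. Measurability will refer to completed measures. The conditions on laminations that appear below are Boolean combinations of analytic conditions, and so are measurable.

\begin{lemma}\label{neutral facts}
For a neutral measure, almost every $x$ has the following properties.
\begin{enumerate}
\item If $\eta$ is supported in $\Lambda_x$ then $\|\eta_t\|\le e^{o(|t|)}$ as $t\to\pm\infty$.
\item No leaf of $\Lambda_x$ is carried by any $S_j$.
\item $\Lambda_x$ does not have holonomy.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{formula} gives $\|\eta_T\|\le B_T(x)\|\eta\|$, so (1) follows from Lemma~\ref{maximal} and time reversal. The leaves carried by $S_j$ form a closed invariant set, which supports a current if it is non-empty. So (2) follows from (1) and Lemma~\ref{surfaces}(2).

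For (3), suppose that $\ell_0,\dots,\ell_k=w\ell_0$ is a chain as in the definition of holonomy, with consecutive repetitions removed. If $k=0$ then the axis of $w$ is a leaf and (1) contradicts (Growth). Otherwise extend the chain by $\ell_{i+k}=w\ell_i$. Consecutive leaves span an ideal triangle. Its center is within bounded distance of the projection, to either leaf, of the remaining vertex. By Lemma~\ref{sections}, the centers of two consecutive triangles are at distance at most $CTB_T(x)$ at time $T$, with $C$ independent of $T$. Summing over one period gives $\|q_Tw\|\le kCTB_T(x)=e^{o(T)}$. This again contradicts (Growth).
\end{proof}

\begin{lemma}\label{selection}
Given a neutral measure, let $x\mapsto\mathcal K_x$ be a measurable equivariant family of non-empty compact sets of unit currents supported in $\Lambda_x$. Then there is a neutral measure for which, almost surely, the current belongs to some $\mathcal K_x$.
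\end{lemma}

\begin{proof}
By the Krylov--Bogolyubov theorem for random compact sets \cite[Section~1.6]{ar}, the given measure lifts to an invariant measure on $\{(x,\eta):\eta\in\mathcal K_x\}$. Take a typical ergodic component and push it forward by $((\omega,\mu),\eta)\mapsto(\omega,\eta)$. The exponent is zero by Lemma~\ref{neutral facts}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{no neutral}]
Suppose that neutral measures exist. Let $r$ be the least integer such that, for some neutral measure, $\Lambda_x$ is almost surely carried by a free factor of rank at most $r$. Call the measures that realize $r$ {\em extremal}. An extremal measure has the following property.
\begin{description}
\item[($*$)] There is no measurable equivariant family of free factor systems $\F_x$, with all components of rank less than $r$, such that $\F_x$ almost surely carries a leaf of $\Lambda_x$.
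\end{description}
Indeed, we could otherwise apply Lemma~\ref{selection} to the unit currents that are supported in $\Lambda_x$ and carried by a single component of $\F_x$. In particular, the free factor support of $\Lambda_x$ is almost surely a single class $[A_x]$ of rank $r$.

\medskip\noindent{\bf Step 1:} {\em For an extremal measure, Lemma~\ref{unfold} applies in $A_x$ for almost every $x$.} There are countably many free factors, so it suffices to consider a set $V=\{x:[A_x]=[A]\}$ of positive measure. We use Atkinson's theorem \cite{at}: for an integrable function of mean zero on an ergodic system, almost every point of a set of positive measure returns to that set infinitely often with Birkhoff sum as close to zero as we please. Applied to $\theta^{-1}$, it gives for almost every $x\in V$ a sequence $T_k\to\infty$ with $\theta^{-T_k}x\in V$ and $\|\mu_{-T_k}\|\le2$.

Thus $q_{-T_k}^{-1}$ has a representative that restricts to an automorphism $\Phi_k$ of $A$. View $\mu$ as a current on $A$. Its support fills $A$, and $\|\Phi_k^{-1}\mu\|$ is bounded. The remaining hypotheses of Lemma~\ref{unfold} follow from (Growth), Lemma~\ref{surfaces}(1) and Lemma~\ref{neutral facts}(2).

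\medskip\noindent{\bf Step 2:} {\em There is an extremal measure for which $\Lambda_x$ is almost surely minimal.} Start with any extremal measure. The free factor systems that carry all but finitely many minimal sublaminations of $\Lambda_x$ are closed under meets, so there is a smallest one $\F_x$. It is equivariant. By Step~1 and Lemma~\ref{unfold}(1), its components have rank less than $r$. By ($*$) and ergodicity, it almost surely carries no leaf. Hence $\Lambda_x$ has only finitely many minimal sublaminations. The unit currents supported on one of them form a compact set $\mathcal K_x$, and Lemma~\ref{selection} gives the required measure.

\medskip\noindent{\bf Step 3:} {\em The contradiction.} Take a typical $x=(\omega,\mu)$ for the measure of Step~2, and $\Phi_k$ as in Step~1. By Lemmas~\ref{neutral facts}(3) and \ref{unfold}(2), after passing to a subsequence there is $a\ne1$ such that $\eta^k=\Phi_k(a)/\|\Phi_k(a)\|$ converges to a unit current $\eta$ supported in $\Lambda_x$. Here lengths are measured in $N$. By (Growth), for large $k$,
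$$\|q_{-T_k}\eta^k\|=\|a\|/\|\Phi_k(a)\|\le\|a\|e^{-\kappa T_k}.$$
So $(\omega,\eta)\in\cZ$ by \eqref{e:easy} and Lemma~\ref{membership}. Proposition~\ref{trap} says that $\|\eta_t\|$ grows exponentially, contrary to Lemma~\ref{neutral facts}(1).
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{From growth to flaring}\label{s:flaring}

\begin{lemma}\label{doubling}
There is $m$ such that $\max_{|t|\le m}\|\mu_t\|>2\|\mu\|$ for every geodesic sequence $s_{-m+1},\dots,s_m$ and every current $\mu\ne0$.
\end{lemma}

\begin{proof}
Otherwise, compactness gives $x\in\X$ with $\|\mu_t\|\le2$ for all $t\in\Z$. The closure of its orbit supports an ergodic measure. By Proposition~\ref{no neutral} and time reversal, we may assume that the exponent of this measure is positive. By Lemma~\ref{membership} the orbit closure meets $\cZ$, so the orbit meets the set $U$ of Proposition~\ref{trap}. Then $\|\mu_t\|$ is unbounded, a contradiction.
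\end{proof}

\begin{corollary}\label{flaring}
\begin{enumerate}
\item $Q$ is hyperbolic.
\item For each $\beta>1$ there is $M$ such that $\max\{\|\mu_M\|,\|\mu_{-M}\|\}\ge\beta\|\mu\|$ for every geodesic sequence $s_{-M+1},\dots,s_M$ and every current $\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1): Take a word of length greater than $2m$ that represents $1\in Q$, and extend it periodically. For $\mu\ne0$ the sequence $\|\mu_t\|$ is periodic and so has a maximum. By Lemma~\ref{doubling}, the subword of length $2m$ centered at a maximum is not geodesic. Thus every such cyclic word can be shortened using a relation of length less than $4m$. Hence $Q$ is finitely presented and satisfies a linear isoperimetric inequality.

(2): Let $\mu\ne0$. By Lemma~\ref{doubling}, the maximum of $\|\mu_t\|$ on $[-M,M]$ is at least $2^{\lfloor M/m\rfloor}\|\mu\|$ and is attained within $m$ of an endpoint. Each step changes length by a bounded factor.
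\end{proof}

\begin{proof}[Proof of (3)$\implies$(1)]
By the combination theorem of Mj and Sardar \cite{ms}, an extension of a hyperbolic quotient $Q$ with non-elementary hyperbolic kernel $N$ is hyperbolic if the following flaring condition holds. For each $k$ there are $M$ and $M'$ such that if $(g_t)$ and $(g'_t)$ are $k$-quasigeodesic lifts to $E$ of one geodesic $[-M,M]\to Q$, and $w_t=g_t^{-1}g'_t\in N$ satisfies $|w_0|\ge M'$, then $\max\{|w_M|,|w_{-M}|\}\ge2|w_0|$.

We have $w_t=\Theta_t(w_0)v_t$, where $\Theta_t$ is conjugation by $g_t^{-1}g_0$ and $v_t=(g_t^{-1}g_0)(g_0'^{-1}g'_t)\in N$. Both range over finite sets depending only on $k$ and $M$, and the $\Theta_t$ represent the elements $q_t$ of a geodesic sequence. Since $N$ is non-elementary, there is a finite subset of $N$ that contains, for each $w_0$, an element $u$ with $\|w_0u\|\ge d(o,w_0o)-C$. Applying Corollary~\ref{flaring}(2) to $w_0u$ gives
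$$\max\{|w_M|,|w_{-M}|\}\ge\frac{\beta}{C'}\,|w_0|-C''.$$
Here $C'$ depends only on the comparison of the word metric on $N$ with $X$, and $C''$ depends on $k$, $\beta$ and $M$. Take $\beta=3C'$ and $M'=C''$.
\end{proof}

\subsection{The remaining implications}

We return to the general setting and the notation of Section~\ref{s:intro}.

\begin{lemma}\label{converse}
Let $E$ act by isometries on a hyperbolic geodesic space $Z$ and let $z\in Z$. There is $C$ such that if $c\in N$ has stable translation length $\tau>0$ in $Z$ and $g\in E$, then
$$d(Nz,g^{-1}Nz)\le C\big(1+\log\|c\|+\log\|\bar gc\|+\log(1+1/\tau)\big).$$
\end{lemma}

\begin{proof}
We use a standard property of loxodromic isometries. There is $K$, depending only on $Z$, such that if $h$ has stable translation length at least $K$, then some point $y_0$ lies within $K$ of $\langle h\rangle\cdot[y,hy]$ for every $y\in Z$. Apply this to $h=c^m$ with $m=\lceil K/\tau\rceil$.

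Choose $g'\in g^{-1}N$ so that $g'^{-1}cg'$ has length $\|\bar gc\|$, and set $y=g'z$. Then $y$ is joined to $hy$ by a path made of $m\|\bar gc\|$ steps of bounded length between points of $g^{-1}Nz$. A geodesic lies in a neighborhood of any path with the same endpoints whose radius is logarithmic in the length of the path \cite[III.H.1.6]{brh}. The set $g^{-1}Nz$ is $h$-invariant because $N$ is normal. Hence
$$d(y_0,g^{-1}Nz)\le C_0\big(1+\log m+\log\|\bar gc\|\big).$$
Add to this the same estimate for $g=1$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
Under (4) we have $d(Nz,g^{-1}Nz)\ge|\bar g|/C-C$. Lemma~\ref{converse} then bounds $|\bar g|$ by a fixed multiple of $\log\|\bar gc\|$ plus a constant depending on $c$. Thus (4)$\implies$(3).

If $E$ is hyperbolic then its Cayley graph satisfies (4). In this case the stable translation lengths of infinite order elements have a positive lower bound, so Lemma~\ref{converse} also gives (2). Finally, (2) implies (3) for any smaller value of $\lambda>1$, and (3)$\implies$(1) was proved in Section~\ref{s:flaring}.
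\end{proof}

\end{document}
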